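\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\allowdisplaybreaks

\begin{document}

\title[Quadratic congruences of large height]{Quadratic congruences of large height and Chebyshev's problem in short intervals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11L07, 11N32 (Primary) 11L20, 11N36 (Secondary)}
\keywords{quadratic congruences, Weyl sums, greatest prime factor, short intervals}

\begin{abstract}
Fix a quadratic field $K$ and $\kappa>0$. We show that the roots modulo primes $p\leq x$ of a monic quadratic polynomial with splitting field $K$ are equidistributed, uniformly for coefficients as large as
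\[
\exp\big((\log x)^{3/2-\kappa}\big).
\]
For a fixed polynomial this is the theorem of Duke--Friedlander--Iwaniec and T\'oth. We also show that if $\exp((\log X)^{2/3+\kappa})\leq N\leq X$, then for a third of the integers $X<n\leq X+N$ the number $n^2+1$ has a prime factor exceeding
\[
N^{1+c(\log N/\log X)^2}.
\]
In particular, Hooley's power saving in Chebyshev's problem persists in intervals of length $X^{\varepsilon}$, for every $\varepsilon>0$. Both results follow from a bound for Weyl sums over quadratic roots at very large frequencies.
\end{abstract}

\maketitle

\section{Introduction}
Many questions about the values of an irreducible quadratic polynomial $g\in\Z[X]$ depend on the distribution of the fractions $\nu/m$, where $g(\nu)\equiv 0\pmod m$. This distribution is measured by the Weyl sums
\begin{equation}\label{weyl}
\sum_{\substack{x<m\leq 2x\\ q\mid m}}\ \sum_{\substack{\nu\bmod m\\ g(\nu)\equiv 0}}e\left(\frac{h\nu}{m}\right),\qquad e(y)=e^{2\pi iy},\quad h\neq0.
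\end{equation}
For $q=1$ and fixed $g$ and $h$, Hooley \cite{H1} bounded \eqref{weyl} by $O(x^{3/4}\log^2x)$. Bykovskii \cite{By} and Hejhal \cite{He} lowered the exponent to $2/3+\varepsilon$.

Bounds that are uniform in $q$ have two well-known applications. The first concerns prime moduli. Duke, Friedlander and Iwaniec \cite{DFI} (for negative discriminants) and T\'oth \cite{To} (for positive discriminants) obtained cancellation in \eqref{weyl} for $q\leq x^{1/2-\varepsilon}$. They deduced that for $0\leq\alpha<\alpha'\leq1$,
\begin{equation}\label{equi}
\#\left\{(p,\nu):p\leq x,\ g(\nu)\equiv0\ (\mathrm{mod}\ p),\ \alpha\leq\frac{\nu}{p}<\alpha'\right\}=(\alpha'-\alpha+o(1))\pi(x).
\end{equation}
The second is Chebyshev's problem. Writing $P^+$ for the greatest prime factor, Hooley \cite{H3} proved for $g(n)=n^2+1$ that
\begin{equation}\label{cheb}
P^+\bigg(\prod_{n\leq N}g(n)\bigg)>N^{1+\delta}
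\end{equation}
with $\delta=1/10$. After several improvements, including \cite{DI,Me}, Grimmelt and Merikoski \cite{GM} reached $\delta=0.312$.

Less is known when $g$ varies. Let $H(g)$ denote the height of $g$, that is, the largest absolute value of a coefficient. Large heights occur naturally. For instance, the values of $n^2+1$ on $X<n\leq X+N$ are the first $N$ values of a polynomial of height $X^2+1$, and the frequency $h$ for $n^2+1$ is essentially the frequency $1$ for $n^2+h^2$. In both examples the splitting field stays fixed.

The known power-saving bounds for \eqref{weyl} become trivial once the frequency or the height passes a fixed power of $x$. For example, Ngo's bound \cite[Theorem 1.1]{Ngo} for positive discriminants is
\[
O\big((x^{12/13}q^{-11/13}|h|^{1/13}+|h|)x^{\varepsilon}\big).
\]
Grimmelt and Merikoski \cite[Theorem 1.2]{GM} prove a version of \eqref{equi} for $an^2+b$ with $a\leq x^{o(1)}$ and square-free $b\leq x^{1+o(1)}$. Hooley's method for polynomials of arbitrary degree \cite{H2} is far less sensitive to the height. However, it saves only a small power of $\log x$ and relies on the moduli being composite, so it gives neither \eqref{equi} nor \eqref{cheb}.

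The situation for linear polynomials is much better. By Vinogradov's method, the fractions $t/p$ with $p\leq x$ are equidistributed modulo $1$ when
\begin{equation}\label{vinrange}
x^{1+\kappa}\leq t\leq\exp\big((\log x)^{3/2-\kappa}\big);
\end{equation}
see \cite{Ju,MRSTT}. In the corresponding range, Jutila \cite{Ju} proved that
\begin{equation}\label{jutila}
P^+\bigg(\prod_{X<n\leq X+N}n\bigg)\gg N^{1+c(\log N/\log X)^2}.
\end{equation}
This comparison leads to the following question.

\begin{question}\label{quest}
Fix a quadratic field $K$ and a number $A\geq1$. Do \eqref{equi} and \eqref{cheb} hold uniformly for monic quadratic $g$ with splitting field $K$ and height at most $x^A$ and $N^A$ respectively, with some $\delta=\delta(K,A)>0$?
\end{question}

We show that the answer is yes, and that one can go as far as in \eqref{vinrange} and \eqref{jutila}. The proof uses a Farey dissection to turn \eqref{weyl} into a bilinear form. Cauchy's inequality then removes the modular inverses, and what is left is a sum with a smooth phase over a lattice.

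\section{Statement of results}
Throughout, $K$ is a fixed quadratic field, real or imaginary, of discriminant $\Delta$. Implied constants may depend on $K$. The ring of integers of $K$ is $\Z[\omega]$, where $\omega=(\Delta+\sqrt\Delta)/2$ has minimal polynomial
\[
f(X)=X^2-\Delta X+\frac{\Delta^2-\Delta}{4}.
\]
For $h\in\Z$ and $t\in\R$ put
\[
\rho_{h,t}(m)=\sum_{\substack{\nu\bmod m\\ f(\nu)\equiv0}}e\left(\frac{h\nu+t}{m}\right),\qquad \rho(m)=\rho_{0,0}(m).
\]
Then $|\rho_{h,t}(m)|\leq\rho(m)\leq\tau(m)$, where $\tau$ is the divisor function. For $T\geq x\geq2$ we write
\[
\lambda(x,T)=\frac{(\log x)^3}{(\log T)^2},
\]
so that $\lambda(x,T)\leq\log x$. The following estimate is proved in Section \ref{mainsect}.

\begin{theorem}\label{mainthm}
For every $0<\varepsilon<1/2$ there is a $\delta=\delta(\varepsilon)>0$ with the following property. Let $x\geq2$ and $1\leq q\leq x^{1/2-\varepsilon}$. Let $h$ be a non-zero integer, let $t$ be real, and let $T\geq\max\{x,|h|,|t|\}$. Then for any interval $I\subseteq(x,2x]$,
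\[
\sum_{\substack{m\in I\\ q\mid m}}\rho_{h,t}(m)\ll_{\varepsilon}\frac{\tau(q)x}{q}\left((h,q)^{1/4}x^{-\delta}+\exp\big(-\delta\lambda(x,T)\big)\right).
\]
\end{theorem}

The range of $q$ is the same as in \cite{DFI,To}. When $(h,q)=1$ we save a power of $x$ for $T=x^A$, however large $A$ is. The first application is to prime moduli.

\begin{corollary}\label{primecor}
Fix $\kappa>0$. As $x\to\infty$,
\begin{equation}\label{primesum}
\sum_{p\leq x}\rho_{h,t}(p)=o(\pi(x))
\end{equation}
uniformly for integers $h\neq0$ and real $t$ with $|h|,|t|\leq\exp((\log x)^{3/2-\kappa})$. Consequently, \eqref{equi} holds uniformly for monic quadratic $g\in\Z[X]$ with splitting field $K$ and
\[
H(g)\leq\exp\big((\log x)^{3/2-\kappa}\big).
\]
\end{corollary}

Some bound on the height is necessary, as one sees by taking $g(n)=n^2+h^2$ with $h=\prod_{p\leq x}p$. The second application is to Chebyshev's problem.

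\begin{corollary}\label{chebcor}
There is a constant $c=c(K)>0$ with the following property. Fix $\kappa>0$, let $N$ be sufficiently large, and let $N\leq T\leq\exp((\log N)^{3/2-\kappa})$. If $g\in\Z[X]$ is a monic quadratic with splitting field $K$ and $H(g)\leq T$, then
\[
P^+(g(n))>N^{1+c(\log N/\log T)^2}
\]
for at least $N/3$ of the integers $1\leq n\leq N$.
\end{corollary}

Taking $g(n)=(X+n)^2+1$, we obtain an absolute constant $c>0$ such that
\[
P^+\bigg(\prod_{X<n\leq X+N}(n^2+1)\bigg)>N^{1+c(\log N/\log X)^2}
\]
for all large integers $X$ and $\exp((\log X)^{2/3+\kappa})\leq N\leq X$. This is the quadratic analogue of \eqref{jutila}. We know of no earlier bound of the form $N^{1+\delta}$ when $N$ is an arbitrarily small power of $X$.

Together, the two corollaries answer Question \ref{quest}. They do not contain the results of \cite{GM}, where the field may vary and the exponent in long intervals is much larger. We have not tried to optimise $c$ or $\delta$.

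\section{Preliminary lemmas}
Vectors are rows, and $\|\cdot\|$ denotes the largest absolute value of an entry or coefficient. We write $F=[a,b,c]$ for the form $F(u)=au_1^2+bu_1u_2+cu_2^2$, and set
\[
F(u,u')=F(u+u')-F(u)-F(u'),\qquad F^{\gamma}(u)=F(u\gamma).
\]
If $F'=[a',b',c']$, put
\[
\langle F,F'\rangle=bb'-2ac'-2a'c.
\]
This pairing is invariant under $\SL_2(\R)$, and $\langle F,F\rangle$ is the discriminant of $F$.

Let $t_1=t+h\Delta/2$. Suppose that $u\in\Z^2$ is primitive and $F(u)>0$. Choose $u^*\in\Z^2$ with $\det(u,u^*)=1$, and define
\begin{equation}\label{psidef}
\psi(F,u)=\frac{\frac h2F(u,u^*)+t_1}{F(u)}.
\end{equation}
Modulo $1$ this is independent of $u^*$, and $\psi(F^\gamma,u)=\psi(F,u\gamma)$ for $\gamma\in\SL_2(\Z)$. Since $u_1u^*-u_1^*u=(0,1)$, we have for $u_1\neq0$ Hooley's identity
\begin{equation}\label{hooley}
\psi(F,u)=\frac{hu_1^*}{u_1}+\Phi_F(u),\qquad \Phi_F(u)=\frac1{F(u)}\left(\frac{h(bu_1+2cu_2)}{2u_1}+t_1\right).
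\end{equation}
This identity also holds for real $F$, $u$ and $u^*$. Our first lemma is the classical correspondence between roots and representations, as used in \cite{H1}.

\begin{lemma}\label{gauss}
There is a finite list of pairs $(F_0,\cJ)$, depending only on $K$, with the following properties. Each $F_0$ is an integral form of discriminant $\Delta$, each $\cJ\subseteq[0,1)$ is an interval, $F_0(1,y)>0$ on the closure of $\cJ$, and
\[
\rho_{h,t}(m)=\sum_{(F_0,\cJ)}\ \sum_{\substack{v\ \mathrm{primitive},\ F_0(v)=m\\ v_1>0,\ v_2/v_1\in\cJ}}e(\psi(F_0,v)).
\]
\end{lemma}
\begin{proof}
The substitution $n=2\nu-\Delta$ identifies the roots of $f$ modulo $m$ with the classes $n\bmod 2m$ satisfying $n^2\equiv\Delta\pmod{4m}$, and $h\nu+t=hn/2+t_1$. Through $n=F(v,v^*)$, these classes correspond to the $\SL_2(\Z)$-orbits of pairs $(F,v)$, where $F$ has discriminant $\Delta$, $v$ is primitive and $F(v)=m$.

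Let $F$ run over representatives of the finitely many classes of forms. The group of automorphs of $F$ in $\SL_2(\Z)$, acting on $\{F>0\}$, has a half-open sector as a fundamental domain. The form $F$ is positive on the closure of this sector away from the origin. Cut the sector along the coordinate axes. Rotations through right angles and the shear $v\mapsto(v_1+v_2,v_2)$ carry each piece into $\{0\leq v_2<v_1\}$, and replace $F$ by an equivalent form $F_0$.
\end{proof}

From now on $F_0$ is one of these forms. Let $\cL_q$ be the set of lattices $\Z v+q\Z^2$ with $v$ primitive. Each has index $q$ in $\Z^2$, and each primitive vector lies in exactly one of them. They correspond to the points of $\mathbb{P}^1(\Z/q\Z)$, so $\#\cL_q\ll q\log 2q$. We call $\Lambda\in\cL_q$ \emph{admissible} if $F_0\equiv0\pmod q$ on $\Lambda$. Thus a primitive $v$ satisfies $q\mid F_0(v)$ exactly when it lies in an admissible lattice. The word ``primitive'', applied to a vector, always refers to $\Z^2$.

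\begin{lemma}\label{lattice}
\begin{enumerate}
\item[(i)] Let $\Lambda$ have index $q$ in $\Z^2$. A bounded convex set of area $V$ that contains the origin contains $O(1+V/q)$ primitive vectors lying in $\Lambda$.
\item[(ii)] There are at most $\tau(q)$ admissible lattices. Every non-zero vector in an admissible lattice has length $\gg\sqrt q$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) A line through the origin contains at most two primitive vectors. If the $k$ points of $\Lambda$ in the set are not collinear, their convex hull splits into at least $k-2$ triangles, each of area at least $q/2$.

(ii) As $\Delta$ is fundamental, $F_0$ is equivalent to a form $[a,b,c]$ with $(a,q)=1$. Its zeros in $\mathbb{P}^1(\Z/q\Z)$ have the shape $(y:1)$, where $ay$ is a root of $X^2+bX+ac$. This polynomial is a translate of $f$, so there are $\rho(q)\leq\tau(q)$ zeros. Finally, if $v\neq0$ lies in an admissible lattice, then $F_0(v)$ is a non-zero multiple of $q$.
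\end{proof}

\begin{lemma}\label{stab}
Let $\Lambda\in\cL_q$ be admissible. For $H\geq2$ and $\epsilon>0$,
\[
\#\{\gamma\in\SL_2(\Z):\Lambda\gamma=\Lambda,\ \|\gamma\|\leq H\}\ll_{\epsilon}H^{\epsilon}\left(1+\frac{H^2}{q}\right).
\]
\end{lemma}
\begin{proof}
Put $F=F_0^\gamma$ and $n=\langle F_0,F\rangle$, so that $n\ll H^2$. Choose a basis $w,w'$ of $\Z^2$ of determinant $1$ with $\Lambda=\Z w+q\Z w'$. In this basis $\gamma$ is triangular modulo $q$, the leading coefficients of $F_0$ and $F$ are divisible by $q$, and their middle coefficients agree modulo $q$. Hence $n\equiv\Delta\pmod q$, which leaves $O(1+H^2/q)$ values of $n$.

Fix $n$. The integral form $Q=\Delta F-nF_0$ satisfies
\[
\langle Q,F_0\rangle=0,\qquad\langle Q,Q\rangle=\Delta(\Delta^2-n^2),\qquad\|Q\|\ll H^2.
\]
The integral forms orthogonal to $F_0$ make up a fixed lattice of rank two, on which the discriminant is anisotropic. Indeed, a non-zero rational form of discriminant $0$ is a multiple of some $(\ell_1u_1+\ell_2u_2)^2$, and the pairing of this square with $F_0$ is $-2F_0(\ell_2,-\ell_1)\neq0$. The divisor bound in a quadratic field therefore leaves $O(H^{\epsilon/2})$ choices for $Q$, and hence for $F$. Given $F$, the matrix $\gamma$ is determined up to an automorph of $F_0$ of size $O(H^2)$. There are $O(\log H)$ of these.
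\end{proof}

Next we need Vinogradov's mean value theorem. Let $J_{s,k}(P)$ be the number of solutions in integers $1\leq a_i\leq P$ of
\[
a_1^j+\dots+a_s^j=a_{s+1}^j+\dots+a_{2s}^j\qquad(1\leq j\leq k).
\]
The classical form of the theorem, with $8k$ iterations, gives the following.

\begin{lemma}[{See \cite[Chapter VI]{Ka}}]\label{vmvt}
There is an absolute constant $C_0$ such that for all integers $k\geq2$ and $P\geq1$, with $s=8k^2$,
\[
J_{s,k}(P)\leq k^{C_0k^3}P^{2s-k(k+1)/2+k^2/2000}.
\]
\end{lemma}

We apply it to a rational phase, following the method of Vinogradov and Korobov (see \cite[\S8.5]{IK}). Individual Taylor coefficients of the phase may vanish, but a recurrence shows that four consecutive ones cannot all be small.

\begin{lemma}\label{vino}
Let $C\geq1$, let $Z$ be sufficiently large in terms of $C$, and put $P=\lfloor Z^{1/3}\rfloor$. Let $A$ be a real polynomial of degree at most $2$ with $\|A\|=Z^Y$, where $Y\geq100$. Let $D(y)=1+d_1y+\dots+d_4y^4$ be a real polynomial with $\|D\|\leq C$ and $|d_4|\geq1/C$. Then
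\[
\sum_{a,b\leq P}e\left(\frac{A(ab/Z)}{D(ab/Z)}\right)\ll P^2\exp\left(-\frac{c_0\log Z}{Y^2}\right),
\]
where $c_0>0$ and the implied constant are absolute.
\end{lemma}
\begin{proof}
We may assume that $Y^2\leq\log Z$. Write $A(y)/D(y)=Z^Y\sum_{j\geq0}r_jy^j$. Then $\max_{j\leq2}|r_j|\asymp_C1$, and
\[
r_j+d_1r_{j-1}+\dots+d_4r_{j-4}=0\qquad(j\geq3),
\]
where $r_{-1}=0$. Running this recurrence forwards and backwards gives a constant $C_1=C_1(C)\geq1$ such that
\[
|r_j|\leq C_1^{j+1}\quad\text{and}\quad\max_{0\leq i\leq3}|r_{j+i}|\geq C_1^{-j-1}\qquad(j\geq0).
\]
Put $\alpha_j=r_jZ^{Y-j}$. For large $Z$ we have $|\alpha_j|\leq Z^{Y-0.99j}$ for all $j\geq1$. Moreover, among any four consecutive positive indices there is one with
\begin{equation}\label{goodj}
|\alpha_j|\geq Z^{Y-1.01j}.
\end{equation}
Let $k=\lceil4Y\rceil$. The terms with $j>k$ change the phase by $O(Z^{-1})$, so it is enough to bound
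\[
V=\sum_{a,b\leq P}e\bigg(\sum_{j=1}^k\alpha_ja^jb^j\bigg).
\]

Let $s=8k^2$ and $L_j=sP^j$. For $\mu\in\Z^k$, let $R(\mu)$ count the $2s$-tuples with $a_1^j+\dots+a_s^j-a_{s+1}^j-\dots-a_{2s}^j=\mu_j$ for all $j\leq k$. Then $R$ is supported on $|\mu_j|\leq L_j$, its sum is $P^{2s}$, and $R(\mu)\leq J_{s,k}(P)$. Two applications of H\"older's inequality give
\begin{align*}
|V|^{4s^2}&\leq P^{8s^2-4s}\sum_{\mu}R(\mu)\bigg|\sum_{a\leq P}e\bigg(\sum_j\alpha_j\mu_ja^j\bigg)\bigg|^{2s}\\
&\leq P^{8s^2-4s}J_{s,k}(P)^2\prod_{j=1}^kP^{2j}W_j,
\end{align*}
where
\[
W_j=P^{-2j}\sum_{|m|\leq L_j}\bigg|\sum_{|n|\leq L_j}e(\alpha_jmn)\bigg|\leq9s^2.
\]
If $0<|\alpha_j|\leq1/2$, we split the range of $m$ into blocks of length about $1/(2|\alpha_j|)$ and find that
\begin{align*}
W_j&\ll P^{-2j}(1+L_j|\alpha_j|)\left(L_j+\frac{\log L_j}{|\alpha_j|}\right)\\
&\ll s^2\left(|\alpha_j|+P^{-j}+\frac{P^{-2j}}{|\alpha_j|}\right)\log L_j.
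\end{align*}
At least $Y/10$ indices $j\in[3Y/2,2Y]$ satisfy \eqref{goodj}. For these, each term in the last bracket is at most $Z^{-0.3Y}$, because $P\geq Z^{0.33}$. Thus $W_j\leq s^2Z^{-Y/4}$ for such $j$. Lemma \ref{vmvt} now yields
\[
\left(\frac{|V|}{P^2}\right)^{4s^2}\leq k^{O(k^3)}Z^{k^2/3000-Y^2/40}\leq Z^{-Y^2/100},
\]
where we used $k\leq5Y$ and $Y^2\leq\log Z$. Since $s^2\ll Y^4$, the lemma follows.
\end{proof}

\section{Proof of Theorem \ref{mainthm}}\label{mainsect}
We may assume that $x$ is large. Fix a pair $(F_0,\cJ)$ and an admissible lattice $\Lambda\in\cL_q$, and put
\[
\cR=\{v\in\R^2:v_1>0,\ v_2/v_1\in\cJ,\ F_0(v)\in I\},\qquad
S=\sum_{\substack{v\in\Lambda\cap\cR\\ v\ \mathrm{primitive}}}e(\psi(F_0,v)).
\]
On $\cR$ we have $|v|\asymp v_1\asymp\sqrt x$. Let $\eta=\varepsilon/10$ and $T_1=|h|+|t_1|\ll T$. By Lemmas \ref{gauss} and \ref{lattice}(ii), it suffices to prove that
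\begin{align}
S&\ll (h,q)^{1/4}x^{1-\eta}/q&&\text{if }T_1\leq x^{1+\eta},\label{small}\\
S&\ll (x/q)\exp(-\delta\lambda(x,T))&&\text{if }T_1>x^{1+\eta}.\label{large}
\end{align}
The proof of \eqref{small} is a version of the Poincar\'e series argument of \cite{DFI,To}, which we include in order to have the required uniformity. The new estimate is \eqref{large}. Two of the devices in its proof are familiar from other problems: factoring a matrix to create a bilinear form, as in Bourgain and Kontorovich \cite{BK}, and counting pairs of Farey arcs by the matrix that links them, as in Bombieri and Iwaniec \cite{BI}.

\begin{proof}[Proof of \eqref{small}]
For $z\in\SL_2(\R)$ with top row $v$ and bottom row $v^*$, let
\[
\Psi(z)=\mathbf{1}_{\cR}(v)\,e\left(\frac{hv_1^*}{v_1}+\Phi_{F_0}(v)\right).
\]
With $n(y)=\left(\begin{smallmatrix}1&0\\y&1\end{smallmatrix}\right)$ we have $\Psi(n(y)z)=e(hy)\Psi(z)$. Let $\Gamma\leq\SL_2(\Z)$ consist of the matrices whose upper right entry is divisible by $q$, and define
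\[
\cP(z)=\sum_{\gamma\in n(\Z)\backslash\Gamma}\Psi(\gamma z).
\]
If the top row of $\sigma\in\SL_2(\Z)$ lies in $\Lambda$, then the top rows of the matrices $\gamma\sigma$ run once over the primitive vectors in $\Lambda$. Hence $S=\cP(\sigma)$.

Let $k\in\SL_2(\R)$ satisfy $\|k-1\|\leq x^{-2\eta}$. By \eqref{psidef} and \eqref{hooley}, replacing $z$ by $zk$ has the effect of replacing $\Phi_{F_0}(v)$ by $\Phi_{F_0^k}(v)$ in the phase. This is a change of $O(x^{-2\eta}T_1/x)=O(x^{-\eta})$. The cutoff changes only when $v$ is within $O(x^{1/2-2\eta})$ of the boundary of $\cR$. The points of $\Lambda$ are $\gg\sqrt q$ apart, so there are $O(x^{1-2\eta}/q)$ such $v$, and $O(x/q)$ terms in all. Therefore
\[
\cP(\sigma k)=S+O(x^{1-\eta}/q).
\]
The set of these $\sigma k$ has measure $\gg x^{-6\eta}$. It injects into $\Gamma\backslash\SL_2(\R)$, since $\sigma^{-1}\Gamma\sigma\subseteq\SL_2(\Z)$. It follows that
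\begin{equation}\label{thicken}
S\ll x^{1-\eta}/q+x^{3\eta}\|\cP\|_{L^2(\Gamma\backslash\SL_2(\R))}.
\end{equation}

We compute the norm by unfolding. Haar measure is $dv\,d\xi$, where $\xi=v_1^*/v_1$. For $b\neq0$,
\[
\begin{pmatrix}a&b\\c&d\end{pmatrix}=n(d/b)\,w_b\,n(a/b),\qquad w_b=\begin{pmatrix}0&b\\-1/b&0\end{pmatrix}.
\]
Summing over the double cosets of $n(\Z)$ gives
\[
\|\cP\|_{L^2}^2=O(x)+\sum_{\substack{b\neq0\\ q\mid b}}S(h,h;|b|)\int_{\SL_2(\R)}\overline{\Psi(z)}\Psi(w_bz)\,dz,
\]
where $S(h,h;|b|)$ is the Kloosterman sum. The integrand vanishes unless $v\in\cR$ and $bv^*\in\cR$. This forces $|b|=|\det(v,bv^*)|\ll x$ and $\xi\ll1/|b|$, so the integral is $O(x/|b|)$. Weil's bound $|S(h,h;b)|\leq\tau(b)(h,b)^{1/2}b^{1/2}$ \cite[Corollary 11.12]{IK} and the bound $\tau(h)\leq x^{o(1)}$ now give
\[
\|\cP\|_{L^2}^2\ll x+(h,q)^{1/2}x^{3/2+\eta}/q.
\]
The second term dominates. Substituting into \eqref{thicken},
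\[
S\ll\frac xq\left(x^{-\eta}+(h,q)^{1/4}x^{4\eta}\left(\frac{q^2}{x}\right)^{1/4}\right).
\]
Since $(q^2/x)^{1/4}\leq x^{-5\eta}$, this proves \eqref{small}.
\end{proof}

\begin{proof}[Proof of \eqref{large}]
Set
\[
B=x^{1/4},\qquad Z=x^{\eta/200},\qquad L=Z^{1/10}.
\]
Note that $q\leq B^2x^{-\varepsilon}$.

\emph{Step 1: the Farey dissection.} For consecutive Farey fractions $r_2/r_1<s_2/s_1$ of order $B$ in $[0,1]$, let $\beta\in\SL_2(\Z)$ have rows $r=(r_1,r_2)$ and $s=(s_1,s_2)$. Recall that
\[
r_1,s_1\leq B<r_1+s_1,\qquad\sum_\beta\frac1{r_1s_1}=1,
\]
and that $\beta$ is determined by $r$, and also by $(r_1,s_1)$. The primitive $v$ with $v_1>0$ whose slope lies in the arc $[r_2/r_1,s_2/s_1)$ are the vectors $u\beta$ with $u$ primitive, $u_1>0$ and $u_2\geq0$. Put
\[
F_\beta=F_0^\beta,\qquad\Lambda_\beta=\Lambda\beta^{-1}\in\cL_q,\qquad\cR_\beta=\{u:u_1>0,\ u_2\geq0,\ u\beta\in\cR\}.
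\]
By \eqref{hooley},
\begin{equation}\label{bilinear}
S=\sum_\beta\ \sum_{\substack{u\in\Lambda_\beta\cap\cR_\beta\\ u\ \mathrm{primitive}}}e\left(\frac{hu_1^*}{u_1}\right)e\big(\Phi_{F_\beta}(u)\big).
\end{equation}
The first exponential does not depend on $\beta$.

\emph{Step 2: discarding some arcs.} By Lemma \ref{lattice}(i), the number of terms in \eqref{bilinear} belonging to a given $\beta$ is
\[
\ll1+\frac{x}{qr_1s_1}\ll\frac{x}{qr_1s_1}.
\]
First discard those $\beta$ with $\min(r_1,s_1)<B/L$. There are at most $2j$ matrices with $\min(r_1,s_1)=j$, and they have $r_1s_1\gg jB$. The cost is therefore $O(x/(qL))$. Each remaining $\beta$ contributes $O(LB^2/q)$.

Next discard the arcs that are not contained in $\cJ$. At most two of these contribute to $S$.

Finally, let $\ell=qZ^2/B$ and discard those $\beta$ for which $\Lambda_\beta$ contains a vector $w$ with $0<|w|\leq\ell$. In this case $v=w\beta\in\Lambda$ satisfies $0<|v|\ll\ell B$ and $|\det(r,v)|\leq\ell$. Given $v$, Lemma \ref{lattice}(i) leaves $O(\ell B/|v|)$ choices for $r$. By Lemma \ref{lattice}(ii), $\Lambda$ has $O(y^2/q)$ non-zero vectors of length at most $y$, for every $y>0$. The number of such $\beta$ is thus $O((\ell B)^2/q)=O(qZ^4)$.

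The last two removals cost $O(LZ^4B^2)=O(x/(qL))$. For every surviving $\beta$, Minkowski's theorem shows that
\begin{equation}\label{basis}
\Lambda_\beta\text{ has a basis of vectors of length }O(B/Z^2).
\end{equation}
Since the arc of $\beta$ lies in $\cJ$, we also have
\begin{equation}\label{Fsize}
F_\beta(u)\asymp(r_1u_1+s_1u_2)^2\qquad(u_1,u_2\geq0).
\end{equation}

\emph{Step 3: Cauchy's inequality.} Divide the surviving $\beta$ into $O(\log^2x)$ classes according to dyadic conditions $R<r_1\leq2R$ and $R'<s_1\leq2R'$. Fix a non-empty class $\mathcal{B}$ and put $M=x/(qRR')$, so that
\begin{equation}\label{Msize}
B^2/q\ll M\ll LB^2/q.
\end{equation}
The regions $\cR_\beta$ with $\beta\in\mathcal{B}$ lie in one rectangle with sides $\asymp B^2/R$ and $\asymp B^2/R'$. By \eqref{basis}, this rectangle contains $O(M)$ points of any $\Lambda_\beta$.

For $\Lambda'\in\cL_q$, let $S(\Lambda')$ be the part of \eqref{bilinear} with $\beta\in\mathcal{B}$ and $\Lambda_\beta=\Lambda'$. Apply Cauchy's inequality in $u$, and then drop the condition that $u$ be primitive. This gives
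\begin{equation}\label{cauchy}
|S(\Lambda')|^2\ll M\sum_{\substack{\beta,\beta'\in\mathcal{B}\\ \Lambda_\beta=\Lambda_{\beta'}=\Lambda'}}|U(\beta,\beta')|,
\end{equation}
where
\[
U(\beta,\beta')=\sum_{u\in\Lambda'\cap\cR_\beta\cap\cR_{\beta'}}e\big(\Phi_{F_\beta}(u)-\Phi_{F_{\beta'}}(u)\big)\ll M.
\]
For a pair occurring in \eqref{cauchy}, let $r',s'$ be the rows of $\beta'$ and put $d=r_1s_1'-r_1's_1$. We call the pair \emph{close} if $|d|\leq B^2/Z$, and \emph{distant} otherwise.

\emph{Step 4: close pairs.} The matrix $\gamma=\beta^{-1}\beta'$ satisfies $\Lambda\gamma=\Lambda$, and its lower left entry is $d$. The relations $r\gamma=r'$ and $r'\gamma^{-1}=r$ give
\[
r_1\gamma_{11}+r_2d=r_1',\qquad r_1'\gamma_{22}-r_2'd=r_1,\qquad r_1\gamma_{12}+r_2\gamma_{22}=r_2'.
\]
As $r_1\asymp r_1'$, these imply $\|\gamma\|\ll1+|d|$. Given $\gamma$, the first relation confines $r_2/r_1$ to an interval of length $O(1/(1+|d|))$. This leaves $O(B^2/(1+|d|))$ choices for $\beta$, and $\beta'$ is then determined. Applying Lemma \ref{stab} in dyadic ranges of $1+|d|$, we find that the total number $E$ of close pairs, over all $\Lambda'$, satisfies
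\begin{equation}\label{close}
E\leq x^{o(1)}\left(B^2+\frac{B^4}{qZ}\right)\leq\frac{x^{1+o(1)}}{qZ}.
\end{equation}

\emph{Step 5: the phase of a distant pair.} Write $F=F_\beta=[a,b,c]$ and $F'=F_{\beta'}=[a',b',c']$. From \eqref{hooley},
\[
\Phi_F-\Phi_{F'}=\frac{G}{FF'},\qquad G=\frac h2J+t_1(F'-F),
\]
where $J=[a'b-ab',\,2(a'c-ac'),\,b'c-bc']$. Let $n=\langle F,F'\rangle$. Direct calculation shows that $\langle J,F\rangle=\langle J,F'\rangle=0$ and $\langle J,J\rangle=n^2-\Delta^2$. Hence
\begin{equation}\label{pairings}
\langle G,F\rangle=t_1(n-\Delta),\qquad\langle G,J\rangle=\frac h2(n^2-\Delta^2).
\end{equation}
Since $s=(s_1/r_1)r+(0,1/r_1)$, the coefficients of $F$ differ by $O(L)$ from those of $\phi\cdot(r_1u_1+s_1u_2)^2$, where $\phi=F_0(1,r_2/r_1)\asymp1$. The same applies to $F'$, with a factor $\phi'\asymp1$. Thus
\[
n=-2\phi\phi'd^2+O(LB^2),
\]
and so $|n|\gg B^4/Z^2$ for a distant pair. As $\|F\|,\|F'\|\ll B^2$ and $\|J\|\ll B^4$, it follows from \eqref{pairings} that
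\begin{equation}\label{Gsize}
T_1B^2Z^{-4}\ll\|G\|\ll T_1B^4.
\end{equation}

\emph{Step 6: cancellation for distant pairs.} Let $\cR'$ be the part of $\cR_\beta\cap\cR_{\beta'}$ with $u_1\geq u_2$. By \eqref{basis} there is a vector $w$ with
\[
w/Z\in\Lambda',\qquad w=(B,2B)+O(B/Z).
\]
The part with $u_1<u_2$ is treated identically, using $(2B,B)$ instead.

Let $P=\lfloor Z^{1/3}\rfloor$. The boundary of $\cR'$ lies on $O(1)$ line segments and conic arcs of length $O(LB)$. By \eqref{basis}, the number of points of $\Lambda'$ within $O(BZ^{-1/3})$ of the boundary is $O(LB^2Z^{-1/3}/q)$, which is $O(MZ^{-1/5})$. Therefore
\begin{equation}\label{shift}
\begin{split}
\sum_{u\in\Lambda'\cap\cR'}e\left(\frac{G}{FF'}(u)\right)
&=\frac1{P^2}\sum_{u\in\Lambda'\cap\cR'}\ \sum_{i,j\leq P}e\left(\frac{G}{FF'}\Big(u+\frac{ij}{Z}w\Big)\right)\\
&\qquad+O(MZ^{-1/5}).
\end{split}
\end{equation}
Fix $u\in\cR'$, so that $B\ll|u|\ll LB$, and put
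\[
A(y)=\frac{G(u+yw)}{F(u)F'(u)},\qquad D(y)=\frac{F(u+yw)F'(u+yw)}{F(u)F'(u)}.
\]
By \eqref{Fsize}, the values of $F$ and $F'$ at $u$, $w$ and $u+w$ are all $\asymp x$. Hence $D$ satisfies the hypotheses of Lemma \ref{vino} with $C=O(1)$.

The vectors $u$ and $w$ lie in the first quadrant, and the angle between them is $\gg1$. Consequently
\[
\|G\|B^2\ll\max\{|G(u)|,|G(u,w)|,|G(w)|\}\ll\|G\|L^2B^2.
\]
With \eqref{Gsize}, this gives $T_1x^{-1}Z^{-4}\ll\|A\|\ll T_1L^2x^{-1/2}$. Since $T_1>xZ^{200}$, we have $Z^{100}\leq\|A\|\leq T$. Lemma \ref{vino} therefore applies to the inner sum in \eqref{shift}, with $Y\leq\log T/\log Z$. We conclude that for distant pairs,
\begin{equation}\label{distant}
U(\beta,\beta')\ll M\exp(-2\delta_1\lambda(x,T)),
\end{equation}
where $\delta_1=\delta_1(\varepsilon)>0$.

\emph{Step 7: conclusion.} Insert \eqref{distant} into \eqref{cauchy}, and use the trivial bound for close pairs. Take square roots and sum over $\Lambda'$, applying Cauchy's inequality to the close pairs. This gives
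\[
\sum_{\Lambda'}|S(\Lambda')|\ll M(E\cdot\#\cL_q)^{1/2}+M\cdot\#\mathcal{B}\cdot\exp(-\delta_1\lambda(x,T)).
\]
By \eqref{Msize} and \eqref{close}, the first term is at most $x^{1+o(1)}LZ^{-1/2}/q$. The sum of $M\cdot\#\mathcal{B}$ over all classes is $\ll(x/q)\sum_\beta1/(r_1s_1)=x/q$. Adding the terms discarded in Step 2, we obtain
\[
S\ll\frac xq\left(L^{-1}+\exp(-\delta_1\lambda(x,T))\right).
\]
Since $\lambda(x,T)\leq\log x$, this proves \eqref{large}, and with it Theorem \ref{mainthm}.
\end{proof}

\section{Proofs of Corollaries \ref{primecor} and \ref{chebcor}}
We begin by summing Theorem \ref{mainthm} over $q$. Suppose that $T\leq\exp((\log x)^{3/2})$. Then $h$ has $O((\log x)^{3/2})$ prime factors, and so
\[
\sum_{q\leq x}\frac{\tau(q)(h,q)^{1/4}}{q}\ll(\log x)^2\prod_{p\mid h}\big(1+O(p^{-3/4})\big)\leq x^{o(1)}.
\]
Hence, for such $T$,
\begin{equation}\label{typeI}
\sum_{q\leq x^{1/2-\varepsilon}}\ \max_{I\subseteq(x,2x]}\bigg|\sum_{\substack{m\in I\\ q\mid m}}\rho_{h,t}(m)\bigg|\ll_\varepsilon x(\log x)^2\exp\left(-\frac\delta2\lambda(x,T)\right).
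\end{equation}

\begin{proof}[Proof of Corollary \ref{primecor}]
We follow the sieve argument of \cite{DFI}, giving the details to keep track of the uniformity. We may assume that $\kappa<1/2$. Take $T=\exp((\log x)^{3/2-\kappa})$, so that $\lambda=\lambda(x,T)=(\log x)^{2\kappa}$. As $\kappa$ is arbitrary, it suffices to prove \eqref{primesum} for the range $x<p\leq2x$.

Fix $0<\varepsilon<1/20$ and put
\[
w=\exp(\sqrt{\log x}),\qquad z=x^{1/3-\varepsilon},\qquad y=x^{1/2-2\varepsilon}.
\]
Let $c_n=\rho_{h,t}(n)$ for $x<n\leq2x$, and $c_n=0$ otherwise. Let $P^-(n)$ be the least prime factor of $n$, and define
\[
a(n)=1-\#\{p\mid n:z\leq p\leq y\}.
\]
This is bounded for $n\leq2x$.

An integer $n\in(x,2x]$ with $P^-(n)\geq z$ has at most three prime factors. If $n$ is prime then $a(n)=1$, and if $n=p_1p_2$ with $p_1\leq y$ then $a(n)=0$. In all other cases $P^-(n)$ lies in $(y,(2x)^{1/2}]$ or in $[z,(2x)^{1/3}]$. By the estimates of Chebyshev and Mertens, there are $O(\varepsilon x/\log x)$ such $n$ when $x$ is large. Thus
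\begin{equation}\label{sieve1}
\sum_pc_p=\sum_{P^-(n)\geq z}a(n)c_n+O\left(\frac{\varepsilon x}{\log x}\right),
\end{equation}
with an absolute implied constant. By Buchstab's identity, the sum on the right is $\Sigma_1-\Sigma_2$, where
\[
\Sigma_1=\sum_{P^-(n)\geq w}a(n)c_n,\qquad\Sigma_2=\sum_{w\leq p<z}\ \sum_{P^-(m)\geq p}a(m)c_{pm}.
\]

Let $\Pi=\prod_{p<w}p$. Then
\[
\Sigma_1=\sum_{d\mid\Pi}\mu(d)\bigg(\sum_{d\mid n}c_n-\sum_{z\leq p\leq y}\ \sum_{dp\mid n}c_n\bigg).
\]
The terms with $d\leq x^\varepsilon$ contribute $o(x/\log x)$, by \eqref{typeI}. By Rankin's trick with exponent $1/\log w$, the others contribute
\[
\ll x\log x\sum_{\substack{d\mid\Pi\\ d>x^\varepsilon}}\frac{\tau(d)}d\ll x(\log x)^{O(1)}\exp(-\varepsilon\sqrt{\log x}).
\]
Hence $\Sigma_1=o(x/\log x)$.

In $\Sigma_2$, the primes $p\mid h$ contribute $O(x(\log x)^3/w)$. For the other primes we separate the variables using
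\[
\mathbf{1}_{P^-(m)\geq p}=\int_0^1e\big(\xi(P^-(m)-p)\big)\sum_{0\leq j\leq2x}e(-\xi j)\,d\xi,
\]
and split $p$ into dyadic ranges. At the cost of a factor $O(\log^2x)$, we are left with sums
\[
\Sigma=\sum_{m\leq2x/R}a_m\sum_{\substack{R\leq p<2R\\ p<z,\ p\nmid h}}b_pc_{pm},\qquad w\leq R<z,
\]
where $a_m$ and $b_p$ are bounded.

Sort the roots of $f$ modulo $pm$ by their residue $\nu_0$ modulo $m$, and apply Cauchy's inequality over the $O((x/R)\log x)$ pairs $(m,\nu_0)$. When the square is expanded, the terms with $p=p'$ contribute
\[
\ll\sum_p\sum_m\tau(pm)^2\ll x(\log x)^3.
\]
Now suppose that $p<p'$. A root modulo $pm$ and a root modulo $p'm$ which agree modulo $m$ correspond to a unique root modulo $pp'm$, and conversely. The pair $(p,p')$ therefore contributes
\[
b_p\overline{b_{p'}}\sum_{x/p<m\leq2x/p'}\rho_{h(p'-p),\,t(p'-p)}(pp'm),
\]
and the pair $(p',p)$ contributes the complex conjugate.

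Apply Theorem \ref{mainthm} with $q=pp'$, with $x'=xp'$ in place of $x$, and with $T^2$ in place of $T$. This is permitted since $q^2\leq p'z^3=x'x^{-3\varepsilon}\leq(x')^{1-2\varepsilon}$. As $q$ is coprime to $h(p'-p)$, the last sum is $\ll(x/R)e^{-\delta\lambda/4}$. Hence
\[
|\Sigma|^2\ll x^2(\log x)^4\left(w^{-1}+e^{-\delta\lambda/4}\right),
\]
and so $\Sigma_2=o(x/\log x)$. Letting $\varepsilon\to0$ in \eqref{sieve1} proves \eqref{primesum}.

Finally, a monic quadratic $g$ with splitting field $K$ has a root $\theta=k\omega+\ell$, where $k,\ell\in\Z$, $k\neq0$ and $k,\ell\ll H(g)$. Since $g(kX+\ell)=k^2f(X)$, its roots modulo a prime $p\nmid k$ are the classes $k\nu+\ell$ with $f(\nu)\equiv0$. Apart from the $O((\log x)^{3/2})$ primes dividing $k$, the $j$th Weyl sum for \eqref{equi} is therefore $\sum_{p\leq x}\rho_{jk,j\ell}(p)$. For each fixed $j\neq0$ this is $o(\pi(x))$ uniformly in $g$, while $\sum_{p\leq x}\rho(p)\sim\pi(x)$. The Erd\H{o}s--Tur\'an inequality gives \eqref{equi}.
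\end{proof}

\begin{proof}[Proof of Corollary \ref{chebcor}]
We use the method of Chebyshev and Hooley \cite{H3}. Let $\theta=k\omega+\ell$ be a root of $g$, as above. Put
\[
\lambda=\lambda(N,T)\geq(\log N)^{2\kappa},\qquad N_1=Ne^{c\lambda}=N^{1+c(\log N/\log T)^2},
\]
where $0<c<1$ will be chosen below.

We first count the $n\leq N$ with $P^+(g(n))\leq N$. The number $g(n)$ is the norm of $n-\theta$, and $\log|g(n)|\ll\log T$. Let $\mathfrak p$ be a prime ideal above $p$. The integers $n$ with $\mathfrak p^j\mid n-\theta$ lie in at most one class modulo $p^j$, or modulo $p^{\lceil j/2\rceil}$ if $p$ ramifies. An inert prime can divide $n-\theta$ only if it divides $k$. Hence
\begin{align*}
\sum_{n\leq N}\sum_{p\leq N}v_p(g(n))\log p
&\leq N\sum_{\substack{p\leq N\\ p\ \mathrm{split}}}\frac{2\log p}{p-1}+O\bigg(N\sum_{p\mid k\Delta}\frac{\log p}p+\pi(N)\log T\bigg)\\
&=(1+o(1))N\log N.
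\end{align*}
As $g$ is monic, $|g(n)|\geq(N/\log N)^2$ for all but $O(N/\log N)$ values of $n$. So at most $(1/2+o(1))N$ integers $n\leq N$ have $P^+(g(n))\leq N$.

It remains to show that $g(n)$ has a prime factor in $(N,N_1]$ for at most $N/10$ integers $n\leq N$. The primes dividing $k$ account for $O(\log T)$ of these. Fix a Schwartz function $W\geq0$ with $W\geq1$ on $[0,1]$ and $\widehat W$ supported in $[-1,1]$. By Poisson summation,
\[
A_m:=\sum_{\substack{\nu\bmod m\\ f(\nu)\equiv0}}\ \sum_{n\equiv k\nu+\ell\ (m)}W\left(\frac nN\right)=\frac Nm\sum_{j\in\Z}\widehat W\left(\frac{jN}m\right)\rho_{jk,j\ell}(m).
\]
For $p\nmid k$, the number of $n\leq N$ with $p\mid g(n)$ is at most $A_p$. We claim that if $c$ is small enough, then
\begin{equation}\label{claim}
\sum_{M<p\leq2M}A_p\ll\frac N{\log N}\qquad(N\leq M\leq N_1),
\end{equation}
with an implied constant depending only on $K$.

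Let $\gamma$ be the multiplicative function on square-free integers with $\gamma(p)=\rho(p)/(p+1)$. We have $\sum_m\rho(m)m^{-s}=\zeta_K(s)/\zeta(2s)$, and so for square-free $d$,
\[
\sum_{d\mid m}\frac{\rho(m)}{m^s}=\zeta_K(s)\cdot\frac1{\zeta(2s)}\prod_{p\mid d}\frac{\rho(p)}{p^s+1}.
\]
The Dirichlet coefficients $e_n$ of the factor multiplying $\zeta_K(s)$ satisfy $\sum_n|e_n|n^{-2/3}\ll1$, uniformly in $d$. The number of ideals of norm at most $y$ is a constant times $y$, plus $O(y^{2/3})$. Therefore, for a constant $c_K>0$,
\begin{equation}\label{density}
\sum_{\substack{M<m\leq2M\\ d\mid m}}\rho(m)=c_K\gamma(d)M+O(M^{2/3}).
\end{equation}
The upper bound sieve \cite[Lemma 6.3]{IK} supplies weights $|\xi_d|\leq1$, supported on square-free $d<M^{1/4}$, such that $\xi_1=1$, $\sum_{d\mid m}\xi_d\geq0$ for all $m$, and
\[
\sum_d\xi_d\gamma(d)\ll\prod_{p<M^{1/4}}(1-\gamma(p))\ll\frac1{\log M}.
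\]
The left side of \eqref{claim} is at most $\sum_{M<m\leq2M}A_m\sum_{d\mid m}\xi_d$. By \eqref{density}, the term $j=0$ contributes
\[
\ll\frac NM\sum_{M<m\leq2M}\rho(m)\sum_{d\mid m}\xi_d\ll\frac N{\log N}.
\]
There are $O(M/N)$ other values of $j$. For each of them, the function $(N/m)\widehat W(jN/m)$ has size and total variation $O(N/M)$ on $(M,2M]$. Apply partial summation and \eqref{typeI}, with $\varepsilon=1/4$, $x=M$ and $T^3$ in place of $T$. These terms contribute
\[
\ll M(\log M)^2e^{-\delta\lambda/18}\ll N(\log N)^2e^{(c-\delta/18)\lambda}.
\]
If $c\leq\delta/36$, this is $o(N/\log N)$, and \eqref{claim} follows.

The interval $(N,N_1]$ is covered by at most $1+2c\log N$ dyadic intervals. By \eqref{claim}, the number of $n\leq N$ for which $g(n)$ has a prime factor in $(N,N_1]$ is therefore $O(cN)+o(N)$. This is at most $N/10$ if $c=c(K)$ is small enough. Since $1-\frac12-\frac1{10}>\frac13$, the proof is complete.
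\end{proof}

\begin{thebibliography}{99}
\bibitem{BI} E. Bombieri and H. Iwaniec, \emph{On the order of $\zeta(\frac12+it)$}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{13} (1986), 449--472.
\bibitem{BK} J. Bourgain and A. Kontorovich, \emph{On Zaremba's conjecture}, Ann. of Math. (2) \textbf{180} (2014), 137--196.
\bibitem{By} V. A. Bykovskii, \emph{Spectral decompositions of certain automorphic functions and their number-theoretic applications}, Zap. Nauchn. Sem. LOMI \textbf{134} (1984), 15--33.
\bibitem{DI} J.-M. Deshouillers and H. Iwaniec, \emph{On the greatest prime factor of $n^2+1$}, Ann. Inst. Fourier \textbf{32} (1982), no.~4, 1--11.
\bibitem{DFI} W. Duke, J. B. Friedlander and H. Iwaniec, \emph{Equidistribution of roots of a quadratic congruence to prime moduli}, Ann. of Math. (2) \textbf{141} (1995), 423--441.
\bibitem{GM} L. Grimmelt and J. Merikoski, \emph{On the greatest prime factor and uniform equidistribution of quadratic polynomials}, arXiv:2505.00493.
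\bibitem{He} D. A. Hejhal, \emph{Roots of quadratic congruences and eigenvalues of the non-Euclidean Laplacian}, Contemp. Math. \textbf{53} (1986), 277--339.
\bibitem{H1} C. Hooley, \emph{On the number of divisors of quadratic polynomials}, Acta Math. \textbf{110} (1963), 97--114.
\bibitem{H2} C. Hooley, \emph{On the distribution of the roots of polynomial congruences}, Mathematika \textbf{11} (1964), 39--49.
\bibitem{H3} C. Hooley, \emph{On the greatest prime factor of a quadratic polynomial}, Acta Math. \textbf{117} (1967), 281--299.
\bibitem{IK} H. Iwaniec and E. Kowalski, \emph{Analytic Number Theory}, Amer. Math. Soc. Colloq. Publ. \textbf{53}, 2004.
\bibitem{Ju} M. Jutila, \emph{On numbers with a large prime factor II}, J. Indian Math. Soc. (N.S.) \textbf{38} (1974), 125--130.
\bibitem{Ka} A. A. Karatsuba, \emph{Basic Analytic Number Theory}, Springer, 1993.
\bibitem{MRSTT} K. Matom\"aki, M. Radziwi{\l}{\l}, X. Shao, T. Tao and J. Ter\"av\"ainen, \emph{Singmaster's conjecture in the interior of Pascal's triangle}, Q. J. Math. \textbf{73} (2022), 1137--1177.
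\bibitem{Me} J. Merikoski, \emph{On the largest prime factor of $n^2+1$}, J. Eur. Math. Soc. \textbf{25} (2023), 1253--1284.
\bibitem{Ngo} H. T. Ngo, \emph{On roots of quadratic congruences}, arXiv:2107.13301.
\bibitem{To} \'A. T\'oth, \emph{Roots of quadratic congruences}, Int. Math. Res. Not. (2000), no.~14, 719--739.
\end{thebibliography}

\end{document}
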